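# Stationary solutions of the stochastic isentropic Euler equations without damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuan, Tawri and Trivisa constructed statistically stationary solutions of the randomly forced one-dimensional isentropic Euler equations with linear damping $\alpha>0$. We remove the damping, for every adiabatic exponent $\gamma>1$ and noise of any size. In the centre-of-mass frame, entropy solutions obey long-time moment bounds that are uniform down to and including $\alpha=0$. Undamped stationary solutions exist whenever the noise exerts no net force, and some condition of this kind is necessary. The main step shows that an entropy solution with large energy must dissipate.

## 1. Introduction and results

On $\mathbb T=\mathbb R/\mathbb Z$ consider
$$
d\rho+\partial_xq\,dt=0,\qquad dq+\partial_x\Big(\frac{q^2}{\rho}+\kappa\rho^\gamma\Big)dt=-\alpha q\,dt+\rho\,\sigma\cdot dW. \tag{1}
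$$
Here $\gamma=1+2\theta>1$, $\kappa=\theta^2/\gamma$, $\alpha\ge0$, $W$ is a cylindrical Wiener process on $\ell^2$, and $\sigma$ is bounded and $\ell^2$-valued. By scaling, we take the total mass to be $1$.

### Previous results

Martingale entropy solutions of the Cauchy problem were constructed by Berthelin and Vovelle [1] on the torus, and by Chen, Huang and Wang [5] on the line. The paper [1] raises the question of invariant measures for $\alpha=0$ and gives numerical evidence.

Kuan, Tawri and Trivisa [12] obtain, for each $\alpha>0$, a solution whose one-time law is constant. Their bounds depend on $\alpha$, and they leave $\alpha=0$ open. Dai et al. [7] prove convergence to a constant state on an interval, again with damping, for small noise that vanishes at zero momentum.

Stationary solutions without damping are known for scalar conservation laws [9, 10] and for viscous compressible fluids [3, 4]. To my knowledge, there is no corresponding result for (1) beyond degenerate cases, such as equilibria at which the noise vanishes.

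### Entropy solutions

Write $U=(\rho,q)$, $u=q/\rho$ (with $u=0$ in vacuum), $c=\rho^\theta$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Let $Z,Z'$ be independent, with density proportional to $(1-z^2)^\lambda$ on $(-1,1)$, where $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. We write $\operatorname{Av}$ for expectation over $Z,Z'$. The weak entropy pairs [15] are
$$
\eta_g(U)=\rho\operatorname{Av}g(u+cZ),\qquad H_g(U)=\rho\operatorname{Av}\big[(u+\theta cZ)\,g(u+cZ)\big].
$$
If $g$ is convex, so is $\eta_g$. We have $\eta_1=\rho$, $\eta_\xi=H_1=q$ and $H_\xi=\rho u^2+\kappa\rho^\gamma$. Also $\eta_{\xi^2}=\rho u^2+\frac\theta\gamma\rho^\gamma$ is twice the energy density. Put
$$
\mathcal X=\Big\{U\in L^1(\mathbb T)^2:\rho\ge0,\ \int\rho=1\Big\},\qquad M_p(U)=\int\eta_{\langle\xi\rangle^p}(U)\,dx\asymp\int\rho(1+|u|+c)^p\,dx,
$$
with $M_p=\infty$ unless $q=0$ a.e. on $\{\rho=0\}$.

**Definition.** Let $\sigma(t,x)$ be a bounded progressive field on a stochastic basis satisfying the usual conditions. An *entropy solution with force $\sigma$* is an adapted, weakly continuous, $\mathcal X$-valued process $U$, together with an adapted random measure $m\ge0$ on $[0,\infty)\times\mathbb T\times\mathbb R$, with two properties. First, for all $p$ and $T$,
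$$
\sup_{t\le T}M_p(U(t))\quad\text{and}\quad\int_{\{t\le T\}}\langle\xi\rangle^p\,dm\quad\text{have finite moments of all orders.} \tag{2}
$$
Second, for $\varphi\in C_c^\infty((0,\infty)\times\mathbb T)$ and $g\in C^2$ with $g''$ of polynomial growth, almost surely
$$
\iint\Big[\eta_g\varphi_t+H_g\varphi_x+\big(\tfrac12|\sigma|^2\eta_{g''}-\alpha u\eta_{g'}\big)\varphi\Big]dx\,dt+\int\Big(\int\sigma\eta_{g'}\varphi\,dx\Big)\cdot dW=\int\varphi g''\,dm. \tag{3}
$$
The solution is *stationary* if the law of the whole path $U(t+\cdot)$ does not depend on $t$.

For convex $g$ and $\varphi\ge0$, the left side of (3) is nonnegative. These are the entropy inequalities of [1, 12]. In existence statements the stochastic basis is part of the solution.

### Results

For existence we take $\sigma(t)=\sigma[U(t)]$ and assume:

**(N)** The map $\sigma:\mathcal X\to L^1(\mathbb T;\ell^2)$ is continuous, and $|\sigma[U](x)|\le A$.

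This covers $\sigma[U](x)=\sigma(x,\rho(x),q(x))$ for any bounded function that is measurable in $x$ and continuous in $(\rho,q)$. In particular it covers the noise of [12]. Call $U$ *symmetric* if $\rho$ is even and $q$ is odd.

**Theorem 1.** Let $\gamma>1$ and assume (N). Then (1) has a stationary entropy solution, with weakly continuous paths in $L^r(\mathbb T)^2$ for every $r<\infty$, in each of the following cases.

- **(a)** $\alpha>0$.
- **(b)** $\alpha\ge0$, and $\int\rho\,\sigma[U]\,dx=0$ for all $U\in\mathcal X$. The solution then has $\int q=0$.
- **(c)** $\alpha\ge0$, and $\sigma[U]$ is odd whenever $U$ is symmetric. The solution is then symmetric.

Case (a) contains the main theorem of [12], which we do not use. The main new assertions are (b) and (c) with $\alpha=0$.

Any noise satisfies (b) after its net force $\int\rho\sigma$ is subtracted. Case (c) includes a gas in $(0,\frac12)$ with impermeable walls and *any* local noise of the kind above: extend the noise by $\sigma(-x,\rho,-q)=-\sigma(x,\rho,q)$.

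The underlying estimate needs no structure on the noise. Let $\bar u=\int q\,dx$ and $M_p^*(U)=M_p(\rho,q-\bar u\rho)$.

**Theorem 2.** For $p\ge2$ there is $C_p=C(p,\gamma,A,\alpha_0)$ such that every entropy solution with $0\le\alpha\le\alpha_0$ and progressive force $|\sigma|\le A$ satisfies
$$
\limsup_{T\to\infty}\frac1T\int_0^T\mathbb E\,M_p^*(U(t))\,dt\le C_p .
$$
In particular, $\mathbb EM_p^*(U(t))\le C_p$ for every stationary solution.

**Corollary 3.** Assume (N).

1. If $\alpha=0$, every stationary solution has $\int\rho\,\sigma[U]\,dx=0$ for a.e. $t$, almost surely. Its mean dissipation rate is $\mathbb E\,m((0,1]\times\mathbb T\times\mathbb R)=\frac12\mathbb E\int\rho|\sigma[U]|^2dx$.
2. Any sequence of stationary solutions with $\bar u=0$ and $\alpha_n\to0$ has a subsequence converging in law, in $L^1_{\rm loc}$, to an undamped stationary solution. The frictional dissipation $\alpha_n\mathbb E\int\rho u^2$ is $O(\alpha_n)$.
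3. Let $\alpha=0$ and $\sigma=\sigma^0(x)=(a_j\cos2\pi jx,\,a_j\sin2\pi jx)_{j\ge1}$ with $0\ne(a_j)\in\ell^2$. There is no stationary solution. There is, however, a solution that is stationary in its centre-of-mass frame, and its mean dissipation rate is strictly positive.

Uniqueness of entropy solutions is open, so we make no claim about a Markov semigroup or about uniqueness of the stationary law.

### Method

Suppose the energy is large and little is dissipated during a short time. One interaction functional shows that the distribution of kinetic velocities must be widely spread. A second shows that a gas of mean density one cannot keep such a distribution without dissipating. This contradiction is Proposition 6.

Interaction functionals as a quantitative form of compensated compactness go back to Varadhan and Tartar; see Golse and Perthame [11]. The $\rho^{\gamma+1}$ estimate in Step 1 below is a periodic version of one in [6, 13]. Odd generating functions with coercive flux come from [15]. Time splitting for (1) is used in [1, 7], and time averaging on path space in [3].

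Implicit constants depend only on $\gamma$, $A$, $\alpha_0$ and the moment exponents in use. The symbol $c_0$ denotes a positive constant of this kind.

## 2. Kinetic calculus

Since $\lambda>-\frac12$, the density of $Z$ is in $L^2$. Hence
$$
\operatorname{Av}|h(u+cZ)|\lesssim c^{-1/2}\|h\|_{L^2(\mathbb R)}. \tag{4}
$$
Since $\rho=c^{1/\theta}$, any power $(\eta_{\langle\xi\rangle^p})^r$ with $r\ge1$ is bounded by $C\eta_{\langle\xi\rangle^{p'}}$ for some $p'$.

Associate with $U(t)$ the probability measure $F\mapsto\int\rho\operatorname{Av}F(x,u+cZ)\,dx$ on $\mathbb T\times\mathbb R$. By (3), its value on $F=\varphi(x)g(\xi)$ agrees for a.e. $t$ with a càdlàg process.

Using a countable family of such $F$, and (2) for tightness, we see that these measures have essential one-sided limits at every time, with convergence of all moments. Let $f_t$ be the right limit. It is adapted and càdlàg, and it equals the measure associated with $U(t)$ for a.e. $t$.

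Put $v=\theta\xi+(1-\theta)u$, so that $|v-\xi|\lesssim c$ on the support of $f_t$ for a.e. $t$. Then (3) becomes
$$
d\!\int F\,df=\int\big(vF_x-\alpha uF_\xi+\tfrac12|\sigma|^2F_{\xi\xi}\big)df\,dt+\int\sigma F_\xi\,df\cdot dW-\int F_{\xi\xi}\,m(dt,dx,d\xi). \tag{5}
$$
This holds for all smooth $F$ with derivatives of polynomial growth: cut off in $\xi$, approximate in $C^2$ by sums of products, and use (2).

Write $M_p(t)=\int\langle\xi\rangle^pdf_t$. For $p\ge2$, weak lower semicontinuity gives $M_p(U(t))\le M_p(t)$, with equality for a.e. $t$. Take $F=\langle\xi\rangle^p$ in (5). The drift and the stochastic integrand are $O(M_p)$, and $F_{\xi\xi}\ge p\langle\xi\rangle^{p-2}$. The Burkholder–Davis–Gundy and Gronwall inequalities give, for $p,r\ge2$,
$$
\mathbb E\sup_{[s,s+T]}M_p^r+\mathbb E\Big(\int_{\{s<t\le s+T\}}\langle\xi\rangle^{p-2}dm\Big)^r\le C_T\,\mathbb EM_p(s)^r\le C_T\,\mathbb EM_{pr}(s). \tag{6}
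$$

**Lemma 4 (change of frame).** Let $\bar\sigma(t)$ be bounded and progressive. Let $dw=-\alpha w\,dt+\bar\sigma\cdot dW$, where $w(0)$ has all moments, and let $X(t)=\int_0^tw$. If $U$ is an entropy solution with force $\sigma$, then
$$
\tilde\rho(t,x)=\rho(t,x+X),\qquad \tilde u(t,x)=u(t,x+X)-w
$$
define an entropy solution with force $\sigma(t,x+X)-\bar\sigma$.

*Proof.* Let $\tilde f,\tilde m$ be the images of $f,m$ under $(x,\xi)\mapsto(x-X,\xi-w)$. For $F=e^{2\pi ijx+ik\xi}$ we have
$$
\int F\,d\tilde f=e^{-2\pi ijX-ikw}\int F\,df.
$$
Itô's product rule gives (5) with $v,u,\sigma$ replaced by $v-w$, $u-w$, $\sigma-\bar\sigma$. The second-order terms combine because $|\sigma|^2-2\sigma\cdot\bar\sigma+|\bar\sigma|^2=|\sigma-\bar\sigma|^2$. Fourier synthesis and a cutoff give all other test functions. Property (2) follows from Hölder's inequality. ∎

The choice $w=\bar u$, $\bar\sigma=\int\rho\sigma$ gives the *centre-of-mass frame*. There the total momentum is zero and the force is bounded by $2A$.

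Let $K$ be the periodic function with $K(x)=\frac12-x$ on $(0,1)$ and $K(0)=0$. Then $K'=\delta_0-1$. Primes on $f,u,v,c,\sigma$ refer to a second point $(y,\zeta)$.

**Lemma 5 (interaction identity).** Let $\psi_0(\xi,\zeta)$ and $\psi(\xi,\zeta)$ be smooth with derivatives of polynomial growth. Put $\Psi=\psi_0+K(x-y)\psi$ and $Q=\iint\Psi\,df\,df'$. Then
$$
\begin{aligned}
dQ={}&(I_\psi-J_\psi+\mathcal R)\,dt+\iint(\sigma\Psi_\xi+\sigma'\Psi_\zeta)\,df\,df'\cdot dW\\
&-\iint\Psi_{\xi\xi}\,m(dt,dx,d\xi)\,f_{t-}(dy,d\zeta)-\iint\Psi_{\zeta\zeta}\,f_t(dx,d\xi)\,m(dt,dy,d\zeta),
\end{aligned} \tag{7}
$$
where
$$
I_\psi=\theta\int\rho^2\operatorname{Av}\big[c(Z-Z')\,\psi(u+cZ,u+cZ')\big]dx,\qquad J_\psi=\iint(v-v')\psi\,df\,df',
$$
$$
\mathcal R=\iint\Big(\tfrac12|\sigma|^2\Psi_{\xi\xi}+\sigma\cdot\sigma'\Psi_{\xi\zeta}+\tfrac12|\sigma'|^2\Psi_{\zeta\zeta}-\alpha u\Psi_\xi-\alpha u'\Psi_\zeta\Big)df\,df'.
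$$

*Proof.* For $\Psi=F_1(x,\xi)F_2(y,\zeta)$, apply the product rule for semimartingales to (5). This gives (7) with $\iint(v\Psi_x+v'\Psi_y)\,df\,df'$ in place of $I_\psi-J_\psi$. The product of the jumps is accounted for by using $f_t$ rather than $f_{t-}$ in the last term. Approximation extends the formula to all smooth $\Psi$ with derivatives of polynomial growth.

Now replace $K$ by $K*\varrho_n$, with $\varrho_n$ an even mollifier. Then $K*\varrho_n\to K$ boundedly and at every point, so all terms other than the transport term converge. The transport term equals
$$
\iint\varrho_n(x-y)B(x,y)\,dx\,dy-J_\psi,\qquad B(x,y)=\rho(x)\rho(y)\operatorname{Av}[(v-v')\psi],
$$
where $\xi=u+cZ$ and $\zeta=u'+c'Z'$ inside the average.

The function $B$ depends continuously on the values of $(\rho,u)$ at $x$ and $y$. It is bounded by $C\eta(x)\eta(y)$, where $\eta=\eta_{\langle\xi\rangle^p}(U)\in L^2(\Omega\times(0,T)\times\mathbb T)$ for a suitable $p$. Translations are continuous in measure and in $L^2$, so the double integral converges in $L^1(\Omega\times(0,T))$ to $\int B(x,x)\,dx$. At $x=y$ we have $v-v'=\theta c(Z-Z')$, so this limit is $I_\psi$. ∎

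On $[t_0,\infty)$, formulas (5) and (7) also hold for $\mathcal F_{t_0}$-measurable test functions, by approximation with countably valued ones.

## 3. Large energy forces dissipation

In this section and the next, $U$ is an entropy solution with $\int q=0$. Put
$$
e(t)=\int\xi^2df_t,\qquad D(t)=m((0,t]\times\mathbb T\times\mathbb R)+\alpha\int_0^t\!\!\int\rho u^2 .
$$
By (5),
$$
de=-2\,dD+\int\rho|\sigma|^2dx\,dt+2\int q\sigma\,dx\cdot dW. \tag{8}
$$

**Proposition 6.** Let $\beta=\theta/(2\gamma)$ and $\delta=\theta/(20\gamma^2)$. There is $e_0=e_0(\gamma,A,\alpha_0)\ge1$ such that, for each $t\ge0$, almost surely on $\{e(t)\ge e_0\}$,
$$
\mathbb E\Big[\int_{(t,\,t+e(t)^{-\beta}]}\mathbf 1_{\{e(t)/2\le e(s-)\le2e(t)\}}\,dD(s)\ \Big|\ \mathcal F_t\Big]\ge\tfrac13\,e(t)^{\delta-\beta}.
$$

*Proof.* Shift time so that $t=0$. Throughout the proof, $\mathbb P$ and $\mathbb E$ are conditional on $\mathcal F_0$, and each supposition means restriction to an $\mathcal F_0$-measurable event. Set
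$$
V=e(0)^{1/2},\qquad\varepsilon=V^{-\theta/\gamma},\qquad L=\varepsilon^{-1/(5\gamma)}.
$$
Then $\varepsilon=e(0)^{-\beta}$, $L^{1/2}=e(0)^\delta$, $\varepsilon L\le1$ and $V^{-1}\le\varepsilon^2$. We take $V$ large, and $o(1)$ refers to $V\to\infty$.

Let $S_1$ be the first time $D\ge\varepsilon L^{1/2}$. Let $S_2$ be the first time the martingale in (8) has modulus $V^2/4$. Put $S=S_1\wedge S_2\wedge\varepsilon$. Then
$$
V^2/2\le e\le2V^2\quad\text{and}\quad D\le\varepsilon L^{1/2}\qquad\text{on }[0,S). \tag{9}
$$
The martingale in (8) has variance $O(\varepsilon V^2)$ at time $S$, so $\mathbb P(S=S_2)=o(1)$.

The proposition follows if $\mathbb P(S=S_1)\ge\frac13$. It therefore suffices to derive a contradiction from
$$
\mathbb P(S=\varepsilon)\ge\tfrac12. \tag{10}
$$

We use Lemma 5 with $\psi_0=0$ in the following form. For a stopping time $0<S'\le S$,
$$
\mathbb E\int_0^{S'}(I_\psi-J_\psi)\,dt=\mathbb E\big[Q(S'-)-Q(0)-\mathrm{Err}\big], \tag{11}
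$$
where $\mathrm{Err}$ collects the $\mathcal R$-term and the two $m$-terms over the open interval $(0,S')$. A jump at $S'$ plays no role.

**Step 1: the density and the damping.** Take $\psi=\xi$. Then
$$
I_\psi=\kappa\int\rho^{\gamma+1},\qquad J_\psi=\Pi:=\int(\rho u^2+\kappa\rho^\gamma)\asymp V^2,\qquad |Q|+|\mathrm{Err}|\lesssim V.
$$
Since $V\le\varepsilon V^2$, (11) gives
$$
\mathbb E\int_0^SP\,dt\lesssim\varepsilon,\qquad\text{where }P=1+V^{-2}\int\rho^{\gamma+1}dx. \tag{12}
$$
Splitting according to whether $\rho\ge V^{2/\gamma}$, and using $\int\rho=1$, we get
$$
\int\rho^{\gamma+1-j}dx\le V^{2-2j/\gamma}P\qquad(0\le j\le\gamma). \tag{13}
$$
The case $j=1$ gives $\mathbb E\int_0^S\!\int\rho^\gamma=o(\varepsilon V^2)$. By (9) and (10), it follows that $\mathbb E\int_0^S\!\int\rho u^2\gtrsim\varepsilon V^2$.

But $\alpha\int_0^S\!\int\rho u^2\le\varepsilon L^{1/2}$. Hence $\alpha\lesssim L^{1/2}V^{-2}$, and
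$$
\alpha\int\rho|u|\,dx\lesssim L^{1/2}V^{-1}\le L^{-1}\qquad\text{on }[0,S). \tag{14}
$$

**Step 2: the initial velocity distribution is spread out.** Let $N_t$ be the $\xi$-marginal of $f_t$, and define
$$
k(z)=\langle z\rangle^{-1-1/\gamma},\qquad h_t=k*N_t,\qquad\mathcal C(t)=\int h_t\,dN_t\le1 .
$$
Thus $\mathcal C$ measures how concentrated $N_t$ is. The kernel $k$ is an integrable mixture of centred Gaussians, so $\hat k$ is nonnegative, bounded and integrable. Also $|k'|+|k''|\lesssim k$. By Plancherel's theorem and the Cauchy–Schwarz inequality,
$$
\|h_t\|_2+\|h_t\|_\infty\lesssim\mathcal C(t)^{1/2},\qquad|h_t'|+|h_t''|\lesssim h_t. \tag{15}
$$
We claim that
$$
\mathcal C(0)\le\varepsilon^2L^2. \tag{16}
$$

Suppose instead that $b:=\mathcal C(0)^{1/2}>\varepsilon L$. Consider $\Theta(t)=\int h_0\,dN_t$, which starts at $b^2$. By (5), (9), (14) and (15), its finite-variation part on $[0,S)$ is $O(b\varepsilon L^{1/2})=o(b^2)$. Its stochastic integrand is $O(\Theta)$.

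Let $S'$ be the minimum of $S$ and the first time the martingale part of $\Theta$ has modulus $b^2/4$. Then $b^2/2\le\Theta\le2b^2$ on $[0,S')$, so that martingale has variance $O(\varepsilon b^4)$ at $S'$. Thus $\mathbb P(S'<S)\lesssim\varepsilon$, and (10) gives $\mathbb ES'\ge\varepsilon/3$.

Take
$$
\psi(\xi,\zeta)=(\xi-\zeta)g(\zeta),\qquad g(\zeta)=\frac{h_0(\zeta)}{V^2+\zeta^2}.
$$
Zero momentum means $\int\xi\,df=\int v\,df=0$, while $\int v\xi\,df=\Pi$. Therefore
$$
J_\psi=\int(\Pi+v'\zeta)\,g(\zeta)\,df'.
$$
We have $v'\zeta\ge\zeta^2/2-Cc'^2$ and $\|g\|_2\lesssim bV^{-2}$. By (4),
$$
J_\psi\ge c_0\Theta-CbV^{-2}\int\rho c^{3/2}dx,\qquad I_\psi\lesssim bV^{-2}\int\rho^2c^{3/2}dx.
$$
Applying (13) with $j=1+\theta/2$ and $j=\theta/2$ gives
$$
J_\psi-I_\psi\ge c_0b^2-Cb\,\varepsilon P\qquad\text{a.e. on }[0,S').
$$

It remains to bound the right side of (11). Since $|g'|+|g''|\lesssim g$, we have $\psi_{\xi\xi}=0$ and
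$$
|\psi_\xi|+|\psi_{\xi\zeta}|\lesssim\frac b{V^2},\qquad|\psi|+|\psi_\zeta|+|\psi_{\zeta\zeta}|\lesssim\frac bV\Big(1+\frac{|\xi|}V\Big).
$$
As $\int|\xi|\,df\lesssim V$ before $S$, (9) and (14) give $|Q|+|\mathrm{Err}|\lesssim b/V\le b\varepsilon^2$.

Now (11) and (12) yield $\varepsilon b^2\lesssim b\varepsilon^2$, that is, $b\lesssim\varepsilon$. This contradicts $b>\varepsilon L$ and proves (16).

**Step 3: it stays spread out.** Let $S''$ be the minimum of $S$ and the first time $\mathcal C\ge2\varepsilon^2L^2$. Apply Lemma 5 with $\psi_0=k(\xi-\zeta)$ and $\psi=0$, so that $Q=\mathcal C$. The stochastic integrand is $O(\mathcal C)$. By (14) and (15), the other terms are bounded before $S$ by
$$
C\big(\mathcal C(t-)^{1/2}+\mathcal C(t)^{1/2}\big)(dt+dD).
$$
On $\{S''<S\}$, the value $\mathcal C(S'')\ge2\varepsilon^2L^2$ is the maximum of $\mathcal C$ on $[0,S'']$. These other terms therefore contribute at most
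$$
C\,\mathcal C(S'')^{1/2}\varepsilon L^{1/2}\le CL^{-1/2}\,\mathcal C(S'').
$$
By (16), the martingale part is then at least $\varepsilon^2L^2/2$ at $S''$. Its variance at $S''$ is $O(\varepsilon\cdot\varepsilon^4L^4)$. Hence $\mathbb P(S''<S)\lesssim\varepsilon$, and
$$
\mathbb ES''\ge\varepsilon/3,\qquad\mathcal C\le2\varepsilon^2L^2\ \text{ on }[0,S''). \tag{17}
$$

**Step 4: a spread-out distribution is impossible.** Take
$$
\psi=\phi(\xi-\zeta),\qquad\phi(z)=z\,\langle z/L\rangle^{-2-1/\gamma}.
$$
Since $\langle z/L\rangle\ge\langle z\rangle/L$,
$$
|\phi|\le L^3k,\qquad0\le z\phi(z)\le L^3k(z)^{1/(\gamma+1)}.
$$
Also $|\phi'|\lesssim1$ and $|\phi''|\lesssim L^{-1}$. By (9), (14) and (17), before $S''$ we have
$$
|Q|\le L^3\mathcal C\lesssim\varepsilon^{2-1/\gamma}=o(\varepsilon),\qquad|\mathrm{Err}|\lesssim\varepsilon L^{-1}+\varepsilon L^{-1/2}=o(\varepsilon). \tag{18}
$$

We next bound $I_\psi$ from below. For $|z|\le2c$ we have $z\phi(z)\gtrsim z^2\langle c\rangle^{-2-1/\gamma}$, uniformly in $L\ge1$. Since $\theta/\gamma<\frac12$ and $\int\rho^{3/2}\ge1$,
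$$
I_\psi\gtrsim\int\rho^2c^2\langle c\rangle^{-2-1/\gamma}\gtrsim\int_{\{\rho\ge1/2\}}\rho^{3/2}\ge\frac12\int\rho^{3/2}.
$$

For $J_\psi$, write $v-v'=\xi-\zeta+O(c+c')$. Use Jensen's inequality on the first part, and (4) and (15) on the second:
$$
J_\psi\lesssim L^3\mathcal C^{1/(\gamma+1)}+L^3\mathcal C^{1/2}\int\rho^{1+\theta/2}dx.
$$
By (17), $\mathcal C^{1/(\gamma+1)}\lesssim\varepsilon^{1/\gamma}L=L^{-4}$.

Put $a=\theta(\gamma-1)/(2\gamma^2)$. Then $a+\theta/\gamma<1$ and $V^{2a}=\varepsilon^{-1}L^{-5}$. The weighted arithmetic–geometric mean inequality gives
$$
\rho^{\theta/2}=V^{2a}\Big(\frac{\rho^\gamma}{V^2}\Big)^a(\rho^{1/2})^{\theta/\gamma}\le\varepsilon^{-1}L^{-5}\Big(1+\frac{\rho^\gamma}{V^2}+\rho^{1/2}\Big).
$$
Thus $J_\psi\lesssim L^{-1}\big(P+\int\rho^{3/2}\big)$. For large $V$ we conclude that
$$
I_\psi-J_\psi\ge c_0-CL^{-1}P\qquad\text{a.e. on }[0,S'').
$$
By (12) and (17), the left side of (11), stopped at $S''$, is at least $(c_0/3-o(1))\varepsilon$. By (18), the right side is $o(\varepsilon)$. So (10) is impossible. ∎

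## 4. Proof of Theorem 2

By Lemma 4 we may assume $\int q=0$. Let $T\ge1$.

**Moments of the energy.** Let $r\ge3$. Apply Itô's formula to $e^r$ using (8). The jumps of $e$ are downward, and $a^r-b^r\ge a^{r-1}(a-b)$ for $a\ge b\ge0$. Hence
$$
2\,\mathbb E\int_{(0,T+1]}e(s-)^{r-1}dD(s)\le\mathbb Ee(0)^r+C\,\mathbb E\int_0^{T+1}e^{r-1}dt. \tag{19}
$$
Multiplying Proposition 6 by $e(t)^{r-1+\beta}$ and taking expectations gives
$$
\mathbb Ee(t)^{r-1+\delta}\lesssim1+\mathbb E\int_{(t,t+1]}e(s-)^{r-1+\beta}\,\mathbf 1_{\{s-t\le2e(s-)^{-\beta}\}}\,dD(s).
$$
Integrate over $t\in[0,T]$. For fixed $s$, the indicator restricts $t$ to a set of length at most $2e(s-)^{-\beta}$. So (19) yields
$$
\mathbb E\int_0^Te^{r-1+\delta}dt\lesssim T+\mathbb Ee(0)^r+\mathbb E\int_0^{T+1}e^{r-1}dt.
$$
By (6), $\mathbb Ee(t+1)^{r-1}\lesssim1+\mathbb Ee(t)^{r-1}$, so the last integral may be restricted to $[0,T]$. It is then absorbed by Young's inequality, all terms being finite by (2). Therefore
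$$
\mathbb E\int_0^Te^{r-1+\delta}dt\lesssim T+\mathbb Ee(0)^r. \tag{20}
$$

**Higher velocity moments.** Fix $p\ge2$. For $r\ge1$ let $G_r(\xi)=\xi\langle\xi\rangle^{r-1}$. Set
$$
\psi(\xi,\zeta)=C_1G_{p-1/4}(\xi)-G_p(\xi)\langle\zeta\rangle^{-1/4}.
$$
We claim that $I_\psi\ge0$ when $C_1$ is large. Write $R=1+|u|+c$, $\xi=u+cZ$ and $\zeta=u+cZ'$.

Since $G_r'\ge\langle\cdot\rangle^{r-1}$, we have $(\xi-\zeta)(G_r(\xi)-G_r(\zeta))\gtrsim(\xi-\zeta)^2\langle\xi\rangle^{r-1}$. Symmetrize in $Z,Z'$ and restrict to $\{Z\ge\frac12,\,Z'\le0\}$, or to its mirror image if $u<0$. This gives
$$
\operatorname{Av}\big[(\xi-\zeta)G_{p-1/4}(\xi)\big]\gtrsim c^2R^{p-5/4}.
$$
The claim thus follows from
$$
\big|\operatorname{Av}\big[(\xi-\zeta)G_p(\xi)\langle\zeta\rangle^{-1/4}\big]\big|\lesssim c^2R^{p-5/4},
$$
which we check in two cases.

- If $c\le R/4$, then $\langle\cdot\rangle\asymp R$ on $[u-c,u+c]$. Since $\operatorname{Av}(\xi-\zeta)=0$, we may subtract $G_p(u)\langle u\rangle^{-1/4}$ from $G_p(\xi)\langle\zeta\rangle^{-1/4}$ and use the mean value theorem.
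- If $c>R/4$, the left side is at most $CcR^p\operatorname{Av}\langle\zeta\rangle^{-1/4}\lesssim c^{3/4}R^p$. Here we used $\sup_z\operatorname{Av}|Z-z|^{-1/4}<\infty$, which holds because $Z$ has a compactly supported $L^2$ density.

Next, $G_p$ is odd and increasing and $Z$ is symmetric. So $\operatorname{Av}[uG_p(\xi)]$ and $\operatorname{Av}[ZG_p(\xi)]$ are both nonnegative, and
$$
\int vG_p\,df\ge\min(1,\theta)\int\xi G_p\,df\ge c_0M_{p+1}-C.
$$
By Jensen's inequality, $M_2^{-1/8}\le\int\langle\zeta\rangle^{-1/4}df'\le1$. Consequently
$$
J_\psi\le-c_0M_{p+1}M_2^{-1/8}+CM_{p+3/4}+CM_pM_2 .
$$

Apply Lemma 5 to $\Psi=C_2\langle\xi\rangle^p\langle\zeta\rangle^2-K(x-y)\psi$. For large $C_2$, this function is nonnegative and separately convex in $\xi$ and $\zeta$. Thus $Q\ge0$, and both $m$-terms contribute nonpositively to $dQ$.

The transport term is $J_\psi-I_\psi\le J_\psi$. Also $|\mathcal R|\lesssim M_pM_2$ and $Q(0)\lesssim M_{p+2}(0)$. Hence
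$$
\mathbb E\int_0^TM_{p+1}M_2^{-1/8}dt\lesssim\mathbb EM_{p+2}(0)+\mathbb E\int_0^TM_{p+3/4}M_2\,dt.
$$
We have $M_{p+3/4}\le M_{p+1}^{(p+3/4)/(p+1)}$. By Young's inequality there is $r=r(p)$ such that, for every $\nu>0$,
$$
M_p\le M_{p+3/4}M_2\le\nu M_{p+1}M_2^{-1/8}+C_\nu M_2^r.
$$
It follows that
$$
\mathbb E\int_0^TM_p\,dt\lesssim\mathbb EM_{p+2}(0)+\mathbb E\int_0^TM_2^r\,dt.
$$
Since $M_2=1+e$, dividing by $T$ and using (20) proves the theorem. ∎

## 5. Construction and compactness of solutions

Our noise may be nonlocal, and we need to preserve symmetry. We therefore give a construction, starting from two known deterministic results.

**(F1) Bounded solutions [14, 15].** Let $U_0\in\mathcal X$ have bounded density and velocity, and let $\tau>0$. There are a weakly continuous $U:[0,\tau]\to\mathcal X$ with $U(0)=U_0$ and bounded density and velocity, and a finite compactly supported measure $m\ge0$, such that
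$$
\Big[\int\eta_g(U)\varphi\,dx\Big]_0^\tau=\iint(\eta_g\varphi_t+H_g\varphi_x)\,dx\,dt-\int\varphi g''\,dm
$$
for all $g\in C^2$ and $\varphi\in C^1([0,\tau]\times\mathbb T)$.

This is the vanishing viscosity existence theorem in kinetic form. The endpoint $\tau$ is included by weak lower semicontinuity of convex entropies, with $m$ allowed to charge that time. The viscous problems are uniquely solvable, so periodicity and symmetry of the data pass to the solution. For convex $g$ and a.e. $t$,
$$
\int\eta_g(U(\tau))\le\int\eta_g(U(t))\le\int\eta_g(U_0). \tag{21}
$$

**(F2) Compensated compactness [6, §§5–7].** Let $U_n$ be defined on $(0,T)\times\mathbb T$, with $\int_0^TM_p(U_n)\,dt$ bounded for each $p$. Suppose that $\partial_t\eta_g(U_n)+\partial_xH_g(U_n)$ is relatively compact in $H^{-1}_{\rm loc}$ for each $g\in C_c^2(\mathbb R)$. Then a subsequence converges in $L^1$.

Indeed, the div–curl lemma gives the commutation relation for the Young measure. By [6], for every $\gamma>1$ that measure is a point mass in the variables $(\rho,q)$. See also [1, §5].

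### The scheme

Let $\tau=1/n$ and $t_j=j\tau$. Write $\lfloor t\rfloor$ and $\lceil t\rceil$ for the grid points adjacent to $t$.

The relation between $U_0$ and $(U,m)$ in (F1) is Borel. By the Jankov–von Neumann theorem, we can select $(U,m)$ as a universally measurable function of $U_0$, with $U$ symmetric when $U_0$ is.

Start from $U_n(0)=(1,0)$. Given $U_n(t_j)$, let $U_n$ follow the selected solution on $[t_j,t_{j+1})$. For $t\in(t_j,t_{j+1}]$, let $U_n^\sharp(t)$ be the terminal value of that solution; it is $\mathcal F_{t_j}$-measurable. Let $\sigma_n$ consist of the first $n$ components of $\sigma[U_n^\sharp]$. Define $\hat U_n=(\rho_n^\sharp,\rho_n^\sharp\hat u_n)$ on this interval by
$$
d\hat u_n=-\alpha\hat u_n\,dt+\sigma_n\cdot dW,\qquad\hat u_n(t_j+)=u_n^\sharp,
$$
and set $U_n(t_{j+1})=\hat U_n(t_{j+1})$.

This state again has bounded density and velocity, so the scheme continues. It preserves zero momentum in case (b) and symmetry in case (c).

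Let $m_n$ be the sum of the measures from the deterministic steps. By (F1) and Itô's formula,
$$
\begin{aligned}
&\iint\big(\eta_g(U_n)\varphi_t+H_g(U_n)\varphi_x\big)+\iint\big(\tfrac12|\sigma_n|^2\eta_{g''}(\hat U_n)-\alpha\hat u_n\eta_{g'}(\hat U_n)\big)\varphi(\lceil t\rceil,x)\\
&\qquad+\int\Big(\int\sigma_n\eta_{g'}(\hat U_n)\varphi(\lceil t\rceil,x)\,dx\Big)\cdot dW=\int\varphi g''\,dm_n.
\end{aligned} \tag{22}
$$

Between grid points, $M_p(\hat U_n)$ has drift and stochastic integrand $O(M_p(\hat U_n))$. At grid points it jumps down by the integral of $(\langle\xi\rangle^p)''$ against the measure from the corresponding step. So the proof of (6), together with (21), bounds the moments in (2) for $U_n$, $U_n^\sharp$, $\hat U_n$ and $m_n$, uniformly in $n$.

**Lemma 7.** Assume (N). Let $U_n$ be either

- the approximations above, or
- entropy solutions with force $\sigma[U_n]$ and damping $\alpha_n\to\alpha$, for which the moments in (2) are bounded uniformly in $n$.

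Then a subsequence converges in law in $L^1_{\rm loc}([0,\infty)\times\mathbb T)$ to an entropy solution $U$ with force $\sigma[U]$ and damping $\alpha$. Its paths are weakly continuous in every $L^r$, $r<\infty$. Zero momentum and symmetry pass to the limit.

*Proof.* In the second case put $U_n^\sharp=\hat U_n=U_n$, $\sigma_n=\sigma[U_n]$ and $\lfloor t\rfloor=\lceil t\rceil=t$. Then (22) holds with $\alpha_n$ in place of $\alpha$.

We use the following observation, with $R=1+|u|+c$. Suppose $U_n\to U$ in measure on a finite measure space and $\int\rho_nR_n^p$ is bounded for every $p$. Let $B$ be continuous in $(\rho,u)$, with $|B|\lesssim\rho R^p$ for some $p$. Then
$$
B(U_n)\to B(U)\quad\text{in every }L^r,\ r<\infty. \tag{23}
$$
Convergence in measure is clear on $\{\rho>0\}$. On $\{\rho=0\}$ it follows from $\rho_nR_n^p=\rho_n^{1/2}(\rho_nR_n^{2p})^{1/2}$. The moment bounds give uniform integrability.

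*Tightness.* Fix $T$. For $g\in C_c^2$, (22) says that
$$
\partial_t\eta_g(U_n)+\partial_xH_g(U_n)=\mu_{n,g}+\partial_tY_{n,g},\qquad Y_{n,g}(t)=\int_0^{\lfloor t\rfloor}\sigma_n\eta_{g'}(\hat U_n)\cdot dW.
$$
Here $\mu_{n,g}$ is a measure of mass at most $\Lambda_n\|g\|_{C^2}$, where $\mathbb E\Lambda_n$ is bounded.

Since $|\eta_{g'}|\lesssim\rho\|g\|_{H^2}$, the process $Y_{n,g}$ is the pairing of $g$ with a single process $Y_n$ taking values in $\mathcal H=L^2(\mathbb T;H^{-2}(\mathbb R))$. By Itô's isometry,
$$
\mathbb E\|Y_n(t)-Y_n(s)\|_{\mathcal H}^2\le C_T\,|\lfloor t\rfloor-\lfloor s\rfloor|.
$$
Since $\int_0^T(\lfloor s+z\rfloor-\lfloor s\rfloor)\,ds\le C_Tz$ for $0<z<T$, the sequence $Y_n$ is bounded in $L^2(\Omega;H^{1/4}(0,T;\mathcal H))$.

By Markov's inequality there are events $\Omega_n$, with probability uniformly as close to one as we wish, on which $\Lambda_n$, $\|Y_n\|_{H^{1/4}}$ and each $\sup_{t\le T}M_p(U_n)$ obey deterministic bounds independent of $n$.

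Choose any outcomes $\omega_n\in\Omega_n$. Along them, $\partial_tY_{n,g}$ is bounded in $H^{-3/4}_{\rm loc}$, hence relatively compact in $H^{-1}_{\rm loc}$. The measures $\mu_{n,g}$ are bounded, and $\eta_g(U_n)$ and $H_g(U_n)$ are bounded in $L^4$. By Murat's lemma and (F2), the sequence $U_n(\omega_n)$ is relatively compact in $L^1$. The same reasoning applies to any sequence of indices and outcomes in these events. Thus the laws of $U_n$ are tight.

*The three interpolations have the same limit.* In the first case, suppose $U_n(\omega_n)\to U$ in $L^1$. Along a subsequence, for a.e. $t$, we have $U_n(t)\to U(t)$ in $L^1(\mathbb T)$, and the energies converge by (23).

The deterministic equations give $\|U_n^\sharp(t)-U_n(t)\|_{H^{-2}}=O(1/n)$. By (21), the energy of $U_n^\sharp(t)$ is at most that of $U_n(t)$. Hence both weakly lower semicontinuous functionals $\int\rho^\gamma$ and $\int q^2/\rho$ converge along $U_n^\sharp(t)$ to their values at $U(t)$.

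Uniform convexity gives $\rho_n^\sharp\to\rho$ in $L^\gamma$. Any weak $L^2$ limit of $\sqrt{\rho_n^\sharp}\,u_n^\sharp$ then equals $\sqrt\rho\,u$ on $\{\rho>0\}$, and convergence of the norms makes the convergence strong. Thus $U_n^\sharp(t)\to U(t)$ in $L^1(\mathbb T)$.

We integrate in $t$ by dominated convergence. Since the $\omega_n$ were arbitrary, $U_n^\sharp-U_n\to0$ in probability in $L^1_{\rm loc}$. Also $\mathbb E\|\hat U_n(t)-U_n^\sharp(t)\|_{L^1}\le C_Tn^{-1/2}$.

*Passage to the limit.* The measures $m_n$ are tight by (2), for narrow convergence locally in time. By Skorokhod's theorem, we may assume along a subsequence that
$$
(U_n,U_n^\sharp,\hat U_n,m_n,W_n)\to(U,U,U,m,W)\quad\text{almost surely}.
$$
Identity (22) depends only on the joint law [2, Chapter 2]. Independence of future Wiener increments from the past passes to the limit. So $W$ is a Wiener process for the usual augmentation of the filtration generated by $(U,m,W)$.

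By (N), $\sigma_n\to\sigma[U]$ boundedly and in measure. By (23), every integrand on the left of (22) converges in $L^2(\Omega\times(0,T)\times\mathbb T)$.

Stochastic integrals converge in probability when the Wiener processes converge uniformly and the adapted integrands converge in $L^2(0,T;\ell^2)$, both in probability [8, Lemma 2.1]. The right side of (22) converges by the moment bounds on $m_n$. This proves (3).

Fatou's lemma gives (2) with an essential supremum in time. The choices $g=1$ and $g=\xi$ show that $U$ has a version continuous in $H^{-2}$. Lower semicontinuity then gives (2) at all times. These bounds control every $L^r$ norm of $U$, which yields weak continuity in $L^r$. Finally, zero momentum and symmetry are closed conditions. ∎

## 6. Stationary solutions

**Proof of Theorem 1.** Lemma 7, applied to the scheme, gives an entropy solution $U$ on $[0,\infty)$. In cases (b) and (c) it has $\bar u=0$, and in case (c) it is symmetric. In case (a),
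$$
d\bar u=-\alpha\bar u\,dt+\int\rho\sigma\,dx\cdot dW,\qquad\Big|\int\rho\sigma\,dx\Big|\le A,
$$
so every moment of $\bar u(t)$ is bounded uniformly in $t$. Since $M_p\lesssim M_p^*+|\bar u|^p$, Theorem 2 and (2) give, in all three cases,
$$
\sup_{n\ge1}\frac1n\int_0^n\mathbb EM_p(t)\,dt<\infty\qquad\text{for every }p. \tag{24}
$$

Let $s_n$ be uniform on $[0,n]$ and independent of the stochastic basis. Then $U_n=U(s_n+\cdot)$, with the shifted measure, filtration and Wiener increments, is an entropy solution. By (6) and (24), its moments in (2) are bounded uniformly in $n$. Lemma 7 gives a limiting entropy solution.

For fixed $t$, the laws of $U_n$ and $U_n(t+\cdot)$ differ by at most $2t/n$ in total variation. Time shifts are continuous on $L^1_{\rm loc}$, so the limit law is shift invariant. The weakly continuous version is recovered from time averages, so it is a stationary process. ∎

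**Proof of Corollary 3.**

(1) For $\alpha=0$, $\bar u$ is a square-integrable martingale. By stationarity its second moment is constant. Hence its quadratic variation $\int_0^t|\int\rho\sigma\,dx|^2ds$ vanishes.

The function $\mathbb Ee(t)$ is right-continuous and a.e. constant, so it is constant. Taking expectations in (8) gives the dissipation rate.

(2) By Theorem 2 and (6), the moments in (2) are bounded uniformly in $n$, after discarding any mass of $m_n$ at $t=0$. Apply Lemma 7, and note that stationarity passes to the limit. The last assertion follows from $\mathbb E\int\rho u^2\le C_2$.

(3) Suppose a stationary solution exists, and choose $j$ with $a_j\ne0$. By part (1), $\int\rho e^{2\pi ijx}dx\equiv0$. The mass equation then gives $\int qe^{2\pi ijx}dx\equiv0$.

The martingale part of this last process must vanish, so $\int\rho\sigma^0e^{2\pi ijx}dx=0$. In particular
$$
\int\rho\cos^2(2\pi jx)\,dx=\int\rho\sin^2(2\pi jx)\,dx=0,
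$$
which contradicts $\int\rho=1$.

For the existence assertion, apply Theorem 1(b) to $\sigma[U]=\sigma^0-\int\rho\sigma^0$. This gives a stationary solution $\tilde U$ with zero momentum, driven by some $\tilde W$. Apply Lemma 4 to it with $\bar\sigma=-\int\tilde\rho\,\sigma^0$ and $w(0)=0$.

The result is an entropy solution $U$ with force $\sigma^0(x+X)=O(X)\sigma^0(x)$, where $O(X)$ is a block-diagonal rotation of $\ell^2$. By Lévy's characterization, $dW=O(X)^{\mathsf T}d\tilde W$ defines a cylindrical Wiener process. Thus $U$ solves (1) with force $\sigma^0$, and its centre-of-mass version is $\tilde U$.

By part (1), the mean dissipation rate is
$$
\frac12\sum_ja_j^2\,\mathbb E\Big(1-\Big|\int\tilde\rho\,e^{2\pi ijx}dx\Big|^2\Big).
$$
This is strictly positive because $\tilde\rho$ is a probability density. ∎
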